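\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\m{\mathfrak{m}}
\def\eps{\varepsilon}

\begin{document}

\title{Enhanced and weak anomalous dissipation for the\\ 3D Navier--Stokes equations with arbitrarily weak Kraichnan noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Leray solutions of the 3D Navier--Stokes equations on the torus, driven by a fixed Kraichnan transport noise with any H\"older exponent $\alpha\in(0,1)$ and any positive intensity. As the viscosity $\nu$ vanishes, the energy of unforced solutions decays at an exponential rate of order at least $\nu^{1-\delta}$, uniformly over bounded sets of $L^2$-data. If a white-in-time force is added and $\alpha$ is below the Kolmogorov--Richardson value $2/3$, the long-time mean energy is $O(\nu^{-1+\delta})$. This establishes weak anomalous dissipation and an inertial range of constant energy flux. In the inviscid case, no solution with nonzero datum has finite mean enstrophy on an initial time interval. The three results come from one estimate, which shows that the noise makes the velocity gradient grow geometrically along dyadic scales.
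\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the stochastic Navier--Stokes system on $\T^3=(\R/2\pi\Z)^3$,
\begin{equation}\label{NS}
\d u+\Pi(u\cdot\nabla u)\,\d t+\sqrt\gamma\sum_m\Pi(\sigma_m\cdot\nabla u)\circ\d W_m=\nu\Delta u\,\d t+\sum_l g_l\,\d B_l .
\end{equation}
Here $\Pi$ is the orthogonal projection onto the space $H$ of square integrable, divergence free fields with zero mean, $\nu\ge0$ is the viscosity, and $W_m,B_l$ are independent real Brownian motions. The fields $g_l\in H$ inject energy at the rate $\eps=\frac12\sum_l\|g_l\|_{L^2}^2<\infty$. The Stratonovich term is a Kraichnan noise \cite{Kra68} of intensity $\gamma>0$ and H\"older exponent $\alpha\in(0,1)$, defined in \eqref{noise} below. It does not appear in the energy balance, so the energy inequality gives only the decay rate $2\nu$ when $\eps=0$, and the bound $\eps/\nu$ for the mean energy when $\eps>0$. For $\gamma=0$, shear flows attain both. We ask whether a fixed noise, however weak, forces every Leray solution to do better as $\nu\to0$. We first review what is known.

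Luo and Wang \cite[Theorem 1.7]{LW22} proved dissipation enhancement for a viscous dyadic model with energy-preserving noise. Their result, like those of \cite{FGL24, Luo21} for PDEs, rests on the scaling limit of \cite{Gal20}, in which a noise supported on many modes behaves like an eddy viscosity. The noise is chosen after the viscosity, the desired rate and a bound on the data are given, and its intensity is large. The same limit underlies the suppression of blow-up in \cite{FL21} and in the recent work \cite{Agr26}, which treats \eqref{NS} without forcing and also obtains enhanced dissipation. Anomalous dissipation of enstrophy in 2D is produced in \cite{Agr24} by a small noise that depends on the viscosity. Total dissipation of energy is produced in \cite{HPZZ23} by an advecting field that becomes singular at the final time.

A second line of work keeps a rough Kraichnan noise fixed. For passive scalars it causes anomalous dissipation and a sharp gain of $1-\alpha$ derivatives \cite{Row24, GGM24, DGP25}; see \cite{BGM24} for passive magnetic fields. Starting with Coghi and Maurelli \cite{CM26}, this gain has been used to control the nonlinearity of 2D active scalars. The results closest to ours are those of Galeati, Luongo and Pappalettera \cite{GLP26} and of Luo and Tang \cite{LT26}, which include anomalous dissipation of enstrophy in 2D for $\alpha<1/2$. To our knowledge, for the 3D equations no enhancement as $\nu\to0$ was known with a fixed, time-homogeneous noise of small intensity.

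\begin{remark}\label{rem-obstacle}
The 2D arguments absorb the nonlinear term into a coercive term coming from the noise. At wavenumber $K$ the noise acts at the rate $\rho=\gamma K^{2-2\alpha}$, while a 3D field of bounded energy can have strain of size $K^{5/2}$. So the energy bound does not allow such an absorption for any $\alpha$. We use instead that a field of enstrophy $D$ has strain larger than $\rho$ only on a set of measure at most $D/\rho^2$. Outside this set the noise creates, at each dyadic scale, a gradient comparable to the gradient of all larger scales. A convex functional with linear growth detects this effect and loses little on the exceptional set.
\end{remark}

We now specify the noise. Split $\Z^3\setminus\{0\}=\Z^3_+\cup(-\Z^3_+)$ into two disjoint halves. The index is $m=(q,\iota)$ with $q\in\Z^3\setminus\{0\}$ and $\iota\in\{1,2\}$. Let $e_{q,1},e_{q,2}$ be an orthonormal basis of $q^\perp$ with $e_{-q,\iota}=e_{q,\iota}$, and put
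\begin{equation}\label{noise}
\sigma_m=s_me_m,\qquad
s_m(x)=\sqrt2\,\theta_q\begin{cases}\cos(q\cdot x),& q\in\Z^3_+,\\ \sin(q\cdot x),& q\in-\Z^3_+,\end{cases}
\qquad\theta_q=|q|^{-\frac32-\alpha}.
\end{equation}
Set $L_m=\sigma_m\cdot\nabla$ and $A_m=\Pi L_m$. The It\^o form of \eqref{NS} has the additional drift $\gamma Su$, where $S=\frac12\sum_mA_m^2$.

The torus carries the normalized Lebesgue measure. We write $\|\cdot\|_r$ for the $L^r$-norm, $\|\cdot\|=\|\cdot\|_2$, and $\<\cdot,\cdot\>$ for the $L^2$ pairing. Note that $\|v\|\le\|\nabla v\|$ for $v\in H$. The constant implied by $\lesssim$ depends only on $\alpha$.

\begin{definition}\label{def-sol}
A weak solution of \eqref{NS} is an adapted process $u$, on a filtered probability space carrying the Brownian motions, with weakly continuous paths in $H$, such that $\E\sup_{t\le T}\|u(t)\|^2<\infty$ for all $T$ and
$$\d\<u,f\>=\<u,\,u\cdot\nabla f+\nu\Delta f+\gamma Sf\>\,\d t+\sqrt\gamma\sum_m\<u,A_mf\>\,\d W_m+\sum_l\<g_l,f\>\,\d B_l$$
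for every trigonometric polynomial $f\in H$. For $\nu>0$ we call it a Leray solution if there is a set $\mathcal T\subset[0,\infty)$ of full measure, containing $0$, such that for each $s\in\mathcal T$, almost surely for all $t\ge s$,
\begin{equation}\label{energy}
\|u(t)\|^2+2\nu\int_s^t\|\nabla u\|^2\,\d r\le\|u(s)\|^2+2\eps(t-s)+M_t-M_s,
\end{equation}
where $M_t=2\sum_l\int_0^t\<u,g_l\>\,\d B_l$.
\end{definition}

Leray solutions are obtained from Galerkin approximations by the usual compactness method, cf.\ \cite{FG95, MR05}. The truncations of $A_m$ are skew-symmetric, so the approximations satisfy \eqref{energy} with equality. Our results apply to all Leray solutions, with no assumption of uniqueness or regularity.

\subsection{Dissipation enhancement}

\begin{theorem}\label{thm-decay}
For every $\alpha\in(0,1)$ there are $c,\delta>0$ with the following property. Let $\nu,\gamma,L>0$ and $\eps=0$. Then every Leray solution with $\|u(0)\|\le L$ a.s.\ satisfies
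$$\E\sup_{t\ge0}\Big[e^{c\nu\mathcal R^\delta t}\,\|u(t)\|^2\Big]\le4\,\E\|u(0)\|^2,
\qquad\text{where}\quad\mathcal R=\frac{\gamma}{L+\gamma}\Big(\frac\gamma\nu\Big)^{\frac1\alpha-1}.$$
\end{theorem}

For fixed $\gamma$ and $L$ the viscous rate is thus multiplied by a positive power of $1/\nu$. No relation between $\gamma$ and $L$ is needed. The noise may even vanish in the limit, since $\mathcal R\to\infty$ for $\gamma=\nu^a$ with $0\le a<1-\alpha$.

\subsection{Weak anomalous dissipation}

For statistically stationary flows, the property $\nu\,\E\|u\|^2\to0$ is called weak anomalous dissipation. Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW19} showed that, for $\gamma=0$, it implies an averaged form of Kolmogorov's $4/5$ law; there it is a hypothesis. We prove it for \eqref{NS}.

\begin{theorem}\label{thm-WAD}
For every $\alpha\in(0,1)$ there are $C,\delta>0$ such that, for all $\nu,\gamma,\eps>0$, every Leray solution satisfies
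$$\limsup_{T\to\infty}\frac1T\int_0^T\E\|u(t)\|^2\,\d t\le C\,\frac\eps\nu\,\eta_\nu^{\delta},
\qquad\text{where}\quad
\eta_\nu=\eps^{\frac12}\gamma^{-\frac1\alpha}\nu^{\frac1\alpha-\frac32}+\Big(\frac\nu\gamma\Big)^{\frac1\alpha-1}.$$
In particular, if $\alpha<2/3$ and $\gamma,\eps$ are fixed, the mean energy is $O(\nu^{-1+\delta'})$ for some $\delta'>0$ as $\nu\to0$.
\end{theorem}

The threshold has a physical meaning. The noise is faster than the viscosity up to the wavenumber
$$K_\nu=(\gamma/\nu)^{1/(2\alpha)},$$
and the first term of $\eta_\nu$ equals $(K_{\rm Kol}/K_\nu)^2$, where $K_{\rm Kol}=(\eps/\nu^3)^{1/4}$ is the Kolmogorov wavenumber. The two wavenumbers scale alike exactly at $\alpha=2/3$, when the noise obeys Richardson's $4/3$ law. In that case the theorem bounds $\limsup_{\nu\to0}\nu\,\E\|u\|^2$ by $C\eps(\eps/\gamma^3)^{\delta/2}$ for stationary solutions.

Let $\mathsf P_N$ be the projection onto the Fourier modes $|q|\le N$. For a stationary solution, the two advection terms remove energy from these modes at the mean rate
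$$\mathsf F_N=\E\Big[\<u\cdot\nabla u,\mathsf P_Nu\>-\gamma\<Su,\mathsf P_Nu\>-\frac\gamma2\sum_m\|\mathsf P_NA_mu\|^2\Big].$$

\begin{corollary}\label{cor-flux}
Let $\eps_N=\frac12\sum_l\|\mathsf P_Ng_l\|^2$. Every stationary Leray solution satisfies
$$0\le\eps_N-\mathsf F_N\le C\eps N^2\eta_\nu^\delta.$$
Hence, for $\alpha<2/3$ and a fixed noise and force, $\mathsf F_N\to\eps$ as $\nu\to0$ in the range $1\ll N\ll\eta_\nu^{-\delta/2}$.
\end{corollary}

\subsection{Loss of regularity for the Euler equations}

\begin{theorem}\label{thm-Euler}
Let $\alpha\in(0,1)$, $\gamma>0$ and $\nu=0$, and let $u$ be a weak solution of \eqref{NS}. If $\P(u(s)\ne0)>0$, then
$$\E\int_s^t\|\nabla u(r)\|^2\,\d r=\infty\qquad\text{for every }t>s.$$
\end{theorem}

So even smooth data admit no local solution with finite mean enstrophy. For passive scalars, a sharp loss of regularity was proved in \cite{DGP25}.

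\begin{remark}\label{rem-general}
The proofs use only that $\theta_q=\theta_{-q}\lesssim|q|^{-3/2-\alpha}$ for all $q$, together with the reverse inequality at the scales that are visited. If \eqref{noise} is cut off at $|q|\le N$, Theorem \ref{thm-decay} holds with $\mathcal R=\frac{\gamma}{L+\gamma}\min(K_\nu,N/2)^{2-2\alpha}$. A smooth noise of arbitrarily small intensity, chosen independently of $\nu$, therefore multiplies the decay rate by any prescribed factor for all small $\nu$.
\end{remark}

\begin{remark}
We do not obtain bounds independent of $\nu$, that is, the zeroth law of turbulence, and the exponents $\delta$ are small. Weak anomalous dissipation remains open for $\alpha\ge2/3$. The flux $\mathsf F_N$ includes the part carried by the noise, so Corollary \ref{cor-flux} is not a statement about $\gamma=0$.
\end{remark}

Section \ref{sec-prelim} contains the estimates at fixed time and a consequence of \eqref{energy}. The central result, Proposition \ref{prop-key}, is proved in Section \ref{sec-key}, where we also deduce Theorem \ref{thm-Euler}. Sections \ref{sec-decay} and \ref{sec-WAD} treat the unforced and the forced viscous problems, respectively.

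\section{Preliminaries}\label{sec-prelim}

We fix the Littlewood--Paley notation in Section \ref{subsec-basic}, estimate two commutators of the noise in Section \ref{subsec-comm}, and integrate the energy inequality in Section \ref{subsec-energy}.

\subsection{Some basic estimates}\label{subsec-basic}

Take a smooth radial function $\psi:\R^3\to[0,1]$ with $\psi=1$ for $|\xi|\le3/2$ and $\psi=0$ for $|\xi|\ge2$. Put $\varphi=\psi-\psi(2\,\cdot)$, so that $\varphi=1$ on the unit sphere. For $n\ge0$ let $P_{\le n}$ and $P_n$ be the Fourier multipliers with symbols $\psi(2^{-n}q)$ and $\varphi(2^{-n}q)$. On functions with zero mean, $P_{\le n}=\sum_{j=0}^nP_j$. We use three classical facts, see \cite{BCD11, Gra14}:
\begin{itemize}
\item[(i)] Bernstein's inequalities: $2^j\|P_jv\|_r\lesssim\|\nabla P_jv\|_r$, and $\|\nabla v\|_r\lesssim2^j\|v\|_r$ if $v$ has frequencies $|q|\le2^{j+2}$;
\item[(ii)] the Littlewood--Paley inequality $\|(\sum_j|P_jv|^2)^{1/2}\|_{3/2}\lesssim\|v\|_{3/2}$;
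\item[(iii)] the boundedness of $\Pi$, hence of $\Pi^\perp=I-\Pi$, on $L^r(\T^3;\ell^2)$ for $1<r<\infty$.
\end{itemize}

In the rest of this subsection and in the next one, $n\ge0$ is fixed, $K=2^n$, and $v\in H\cap H^1$. Let $\Pi_\xi=I-\xi\otimes\xi/|\xi|^2$. The symbol $\varphi(\xi)\Pi_\xi$ is even, smooth and compactly supported away from $0$. Therefore
\begin{equation}\label{kernel}
P_n\Pi f(x)=\int_{\R^3}k_n(z)f(x-z)\,\d z,\qquad\int_{\R^3}|z|^a|\nabla^bk_n(z)|\,\d z\lesssim K^{b-a}
\end{equation}
for $0\le a\le2$ and $b=0,1,2$, where $k_n$ is a rescaled matrix-valued Schwartz function with $\int k_n=0$. We write $\delta_zf(x)=f(x-z)-f(x)$.

\begin{lemma}\label{lem-nonlinear}
We have $\|P_n\Pi(v\cdot\nabla v)-v\cdot\nabla P_nv\|_1\lesssim K^{-1}\|\nabla v\|^2$.
\end{lemma}

\begin{proof}
Since $P_nv=P_n\Pi v$, the difference equals $\int k_n(z)\,\delta_zv(x)\cdot\nabla v(x-z)\,\d z$. Apply Cauchy's inequality in $x$, the bound $\|\delta_zv\|\le|z|\,\|\nabla v\|$, and \eqref{kernel}.
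\end{proof}

\subsection{Commutators of the noise}\label{subsec-comm}

Let $\partial_m=e_m\cdot\nabla$, so that $L_m=s_m\partial_m$. As $e_m\perp q$, we have $\partial_ms_m=0$. Thus $\partial_m$ commutes with multiplication by $s_m$, as well as with Fourier multipliers. Moreover, for all $x$ and $z$,
\begin{equation}\label{increments}
\sum_m|\delta_zs_m(x)|^2\lesssim\sum_{q\ne0}|q|^{-3-2\alpha}\min(1,|q|^2|z|^2)\lesssim|z|^{2\alpha}.
\end{equation}
Define
\begin{align*}
R_mv&=P_nA_mv-L_mP_nv,\qquad G(v)=K^\alpha\Big(\sum_m|R_mv|^2\Big)^{1/2},\\
\D v&=\frac12\sum_m\big(P_nA_m^2v-2L_mP_nA_mv+L_m^2P_nv\big).
\end{align*}
Moving the derivatives $\partial_m$ onto $P_n$ shows that each of the three terms in the last sum maps $H$ to $L^\infty$ with norm at most $C_n\theta_q^2$. So the series converges absolutely. The size of $\nabla v$ near wavenumber $K$ will be measured by
$$Z(v)=\sum_{j\ge0}2^{-|j-n|}\|\nabla P_jv\|_{3/2}.$$

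The next lemma says that the commutators $R_m$ see the whole gradient of the larger scales.

\begin{lemma}\label{lem-source}
We have
$$\|G(v)\|\lesssim\|\nabla v\|\qquad\text{and}\qquad\|\nabla P_{\le n}v\|_{3/2}\lesssim\|G(v)\|_{3/2}+Z(v).$$
\end{lemma}

\begin{proof}
By \eqref{kernel} and an integration by parts,
\begin{equation}\label{R-kernel}
R_mv(x)=\int k_n(z)\,\delta_zs_m(x)\,\partial_mv(x-z)\,\d z=\int\partial_mk_n(z)\,\delta_zs_m(x)\,v(x-z)\,\d z .
\end{equation}
Minkowski's inequality in $\ell^2$ and in $L^r$, with \eqref{increments} and \eqref{kernel}, gives
$$\|G(v)\|_r\lesssim\min\big(\|\nabla v\|_r,\ K\|v\|_r\big).$$
This proves the first claim. It also shows, with $w=P_{\le n}v$, that
\begin{equation}\label{G-high}
\|G(v-w)\|_{3/2}\lesssim K\sum_{j>n}\|P_jv\|_{3/2}\lesssim Z(v).
\end{equation}

In the first formula of \eqref{R-kernel} for $R_mw$, replace $\partial_mw(x-z)$ by $\partial_mw(x)$, and call the result $R_m^0(x)$. Since $\|\delta_z\nabla w\|_{3/2}\le|z|\,\|\nabla^2w\|_{3/2}$, the same argument yields
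\begin{equation}\label{G-freeze}
K^\alpha\Big\|\Big(\sum_m|R_mw-R_m^0|^2\Big)^{1/2}\Big\|_{3/2}\lesssim K^{-1}\|\nabla^2w\|_{3/2}\lesssim Z(v).
\end{equation}
Let $J=\nabla w(x)$ be the Jacobian matrix. As $s_m$ has frequencies $\pm q$ and $\int k_n=0$, we have $R_m^0(x)=\varphi(q/K)\,s_m(x)\,\Pi_qJe_m$. Pairing the cosine at $q$ with the sine at $-q$, we find
$$K^{2\alpha}\sum_m|R_m^0(x)|^2=K^{-3}\sum_{q\ne0}Q_J(q/K),\qquad Q_J(\xi)=|\xi|^{-3-2\alpha}\varphi(\xi)^2\,|\Pi_\xi J\,\Pi_\xi|^2,$$
with the Frobenius norm. If $\xi$ is a coordinate unit vector, $\Pi_\xi J\,\Pi_\xi$ is a principal $2\times2$ block of $J$, and the three blocks together contain every entry of $J$. Hence the Riemann sum above is a positive definite quadratic form in $J$ for each $n$. So is its limit $\int Q_J\,\d\xi$ as $n\to\infty$. It follows that, uniformly in $n$,
$$|\nabla w(x)|^2\lesssim K^{2\alpha}\sum_m|R_m^0(x)|^2.$$
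The second claim follows from this bound, \eqref{G-high}, \eqref{G-freeze} and the triangle inequality.
\end{proof}

In contrast, the operator $\D$ sees only the scales near $K$.

\begin{lemma}\label{lem-drift}
We have $\|\D v\|_{3/2}\lesssim K^{1-2\alpha}Z(v)$.
\end{lemma}

\begin{proof}
Write $A_m^2=\Pi L_m^2-\Pi L_m\Pi^\perp L_m$. Then $\D=\D_1+\frac12P_n\mathcal N$, where
$$\D_1=\frac12\sum_m\big(P_n\Pi L_m^2-2L_mP_n\Pi L_m+L_m^2P_n\Pi\big),\qquad\mathcal N=-\sum_m\Pi L_m\Pi^\perp L_m .$$

\textbf{Step 1: the double commutator.} For smooth $f$,
$$\D_1f(x)=\frac12\sum_m\int k_n(z)\,|\delta_zs_m(x)|^2\,\partial_m^2f(x-z)\,\d z=\frac12\sum_m\int\partial_m^2k_n(z)\,|\delta_zs_m(x)|^2f(x-z)\,\d z .$$
By \eqref{increments} and \eqref{kernel},
$$\|\D_1P_jv\|_{3/2}\lesssim K^{-2\alpha}\min(2^{2j},K^2)\,\|P_jv\|_{3/2}\lesssim K^{1-2\alpha}2^{-|j-n|}\|\nabla P_jv\|_{3/2}.$$
Summation over $j$ gives the required bound for $\D_1v$.

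\textbf{Step 2: the stochastic pressure.} Let $f\in H$ have frequencies at most $4K$. The Lie bracket $\sigma_m\cdot\nabla f-f\cdot\nabla\sigma_m$ belongs to $H$, so $\Pi^\perp L_mf=\Pi^\perp(f\cdot\nabla\sigma_m)$. Use this identity for $|q|\le K$, and keep $\Pi^\perp L_mf$ for $|q|>K$. By (iii) and (i), for $r=3/2$ and $r=3$,
\begin{equation}\label{pressure}
\begin{aligned}
\Big\|\Big(\sum_m|\Pi^\perp L_mf|^2\Big)^{1/2}\Big\|_r
&\lesssim\Big(\sum_{|q|\le K}\theta_q^2|q|^2\Big)^{1/2}\|f\|_r+\Big(\sum_{|q|>K}\theta_q^2\Big)^{1/2}\|\nabla f\|_r\\
&\lesssim K^{1-\alpha}\|f\|_r .
\end{aligned}
\end{equation}
A translation acts on each pair $(\sigma_{q,\iota},\sigma_{-q,\iota})$ by a rotation. Hence $\mathcal N$ commutes with translations, and therefore with $P_n$ and $P_{\le n+1}$. Given $h\in L^3$, put $f=\Pi P_{\le n+1}h$. Then \eqref{pressure} implies
$$|\<P_n\mathcal Nv,h\>|=\Big|\sum_m\<\Pi^\perp L_mP_nv,\Pi^\perp L_mf\>\Big|\lesssim K^{2-2\alpha}\|P_nv\|_{3/2}\|h\|_3 .$$
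By duality and (i), $\|P_n\mathcal Nv\|_{3/2}\lesssim K^{1-2\alpha}Z(v)$.
\end{proof}

\subsection{A consequence of the energy inequality}\label{subsec-energy}

\begin{lemma}\label{lem-energy}
Let $u$ be a Leray solution. There is a nonnegative process $U$, equal to $0$ if $\eps=0$, such that almost surely for all $t\ge0$,
$$\|u(t)\|^2\le e^{-2\nu t}\|u(0)\|^2+U_t,\qquad\text{and}\qquad\limsup_{t\to\infty}\E\,U_t^2\le6\,(\eps/\nu)^2.$$
\end{lemma}

\begin{proof}
Put $X_t=\|u(t)\|^2$, $V_t=X_t+2\nu\int_0^tX_r\,\d r$ and $N_t=V_t-2\eps t-M_t$. By \eqref{energy}, Poincar\'e's inequality and Fubini's theorem, almost surely $N_t\le N_r$ for $r=0$ and for a.e.\ $r\le t$. Solving for $X$ gives
$$X_t=V_t-2\nu\int_0^te^{-2\nu(t-r)}V_r\,\d r .$$
In this formula the part $N$ of $V$ contributes at most $e^{-2\nu t}N_t\le e^{-2\nu t}X_0$, and the part $2\eps t$ contributes at most $\eps/\nu$. The part $M$ contributes $I_t=\int_0^te^{-2\nu(t-r)}\,\d M_r$. So we may take $U_t=\eps/\nu+|I_t|$.

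Since $\E I_t=0$, we also get $\E X_t\le e^{-2\nu t}\E X_0+\eps/\nu$. As $\d[M]_t\le8\eps X_t\,\d t$, It\^o's isometry gives $\limsup_{t\to\infty}\E I_t^2\le2(\eps/\nu)^2$, and the bound on $U$ follows.
\end{proof}

\section{Growth of the gradient across scales}\label{sec-key}

The following estimate improves Poincar\'e's inequality along solutions. It does not use \eqref{energy}.

\begin{proposition}\label{prop-key}
There is $\delta_0=\delta_0(\alpha)\in(0,1/4]$ with the following property. Let $\nu\ge0$ and $T>0$, and let $K_*>0$ satisfy $\nu K_*^{2\alpha}\le\gamma$. Let $u$ be a weak solution of \eqref{NS} with
$$D:=\frac1T\,\E\int_0^T\|\nabla u\|^2\,\d t<\infty.$$
Then
$$\frac2T\int_0^{T/2}\E\|u(t)\|\,\d t\lesssim\sqrt D\;\bigg(\frac{\sqrt D+\gamma+1/T}{\gamma K_*^{2-2\alpha}}\bigg)^{\delta_0}.$$
\end{proposition}

Throughout this section we keep these hypotheses and write
$$\Lambda=\sqrt D+\gamma+\frac1T,\qquad\rho_n=\gamma\,2^{(2-2\alpha)n},\qquad\rho_*=\gamma K_*^{2-2\alpha}.$$
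Let $\m$ be the probability measure $\P(\d\omega)\,\frac2T(1-\frac tT)\,\d t\,\d x$ on $\Omega\times[0,T]\times\T^3$, and set
$$a_j=\|\nabla P_ju\|_{L^{3/2}(\m)},\qquad b_n=\|\nabla P_{\le n}u\|_{L^{3/2}(\m)} .$$
Note that $\|\nabla u\|_{L^2(\m)}^2\le2D$.

\subsection{The estimate at one scale}

\begin{lemma}\label{lem-one-scale}
If $2^n\le K_*$ and $\rho_n\ge\Lambda$, then
$$b_n\lesssim\sum_{j\ge0}2^{-|j-n|}a_j+\sqrt D\,(\Lambda/\rho_n)^{1/3}.$$
\end{lemma}

The proof is a renormalization computation in the manner of DiPerna and Lions \cite{DL89}; for transport noise it produces a double commutator, as in \cite{PS18}. In those works the commutators are errors which vanish in the limit. Here the square of the commutator is the main term, and we bound it from below.

\begin{proof}
Write $K=2^n$, $\rho=\rho_n$, $G=G(u)$, $Z=Z(u)$ and $Y=KP_nu$. By (i), $\|Y\|_{3/2}\lesssim Z$ and $\|Y\|\lesssim\|\nabla u\|$. Let $G_i=K^\alpha(\sum_m|(R_mu)_i|^2)^{1/2}$ for $i=1,2,3$, so that $G^2=\sum_iG_i^2$.

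\textbf{Step 1: the convex functional.} Fix $\mu>0$ and a continuous even function $h$ with ${\bf 1}_{[-1,1]}\le h\le{\bf 1}_{[-2,2]}$. Define $\phi\in C^2(\R)$ by
$$\phi(0)=\phi'(0)=0,\qquad\phi''(s)=(\mu+|s|)^{-1/2}\,h(s/\rho).$$
Then $\phi$ is convex, $\phi''$ is bounded, and
\begin{equation}\label{phi}
0\le\phi(s)\le\tfrac43|s|^{3/2},\qquad|\phi'(s)|\le2\min(|s|,2\rho)^{1/2}.
\end{equation}
Put $\Phi(Y)=\sum_i\phi(Y_i)$ and $F(t)=\E\int\Phi(Y(t,x))\,\d x$.

The process $Y$ is a finite dimensional semimartingale, so It\^o's formula applies. The stochastic integrals have mean zero because $\phi'$ is bounded. The second order term due to the additive noise is nonnegative, and we drop it. Thus $F$ is absolutely continuous and $F'\ge\E(I_1+I_2+I_3)$ for a.e.\ $t$, where
\begin{align*}
I_1&=\nu\<\nabla\Phi(Y),\Delta Y\>,\qquad I_2=-K\<\nabla\Phi(Y),P_n\Pi(u\cdot\nabla u)\>,\\
I_3&=\frac\gamma2\sum_m\Big[K\<\nabla\Phi(Y),P_nA_m^2u\>+K^2\int\nabla^2\Phi(Y)(P_nA_mu,P_nA_mu)\,\d x\Big].
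\end{align*}

\textbf{Step 2: estimates of $I_1$, $I_2$ and $I_3$.} By \eqref{phi}, $\|\nabla\Phi(Y)\|_3\lesssim\|Y\|_{3/2}^{1/2}\lesssim Z^{1/2}$. Since $K\le K_*$, we have $\nu K^2\le\rho$. Hence
$$|I_1|\lesssim\nu K^2Z^{3/2}\le\rho Z^{3/2}.$$

Incompressibility gives $\<\nabla\Phi(Y),u\cdot\nabla Y\>=\int u\cdot\nabla(\Phi(Y))\,\d x=0$. By Lemma \ref{lem-nonlinear} and the bound $\|\nabla\Phi(Y)\|_\infty\lesssim\rho^{1/2}$,
$$|I_2|\lesssim\rho^{1/2}\|\nabla u\|^2.$$

For $I_3$, the chain rule and the skew-symmetry of $L_m$ show that, for smooth $f$,
$$K^2\int\nabla^2\Phi(Y)(L_mP_nu,f)\,\d x=-K\<\nabla\Phi(Y),L_mf\>.$$
Insert $P_nA_mu=L_mP_nu+R_mu$ in the quadratic term of $I_3$, and use this identity with $f=L_mP_nu+2R_mu=2P_nA_mu-L_mP_nu$. Since $\gamma K^{2-2\alpha}=\rho$, we obtain
$$I_3=\frac\rho2\sum_i\int\phi''(Y_i)\,G_i^2\,\d x+\gamma K\<\nabla\Phi(Y),\D u\>.$$
By Lemma \ref{lem-drift}, the last term has absolute value $\lesssim\rho Z^{3/2}$.

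Next we integrate in time against $\frac2T(1-\frac tT)$. As $F\ge0$, an integration by parts and \eqref{phi} give
$$\frac2T\int_0^T\Big(1-\frac tT\Big)F'(t)\,\d t\le\frac2{T^2}\int_0^TF(t)\,\d t\lesssim\frac{D^{3/4}}T .$$
By Minkowski's inequality, $\|Z\|_{L^{3/2}(\m)}\le\tilde a_n:=\sum_j2^{-|j-n|}a_j$. Collecting the estimates and dividing by $\rho$, we arrive at
\begin{equation}\label{weighted}
\sum_i\int\phi''(Y_i)\,G_i^2\,\d\m\lesssim\tilde a_n^{3/2}+\frac D{\rho^{1/2}}+\frac{D^{3/4}}{\rho T}.
\end{equation}

\textbf{Step 3: removal of the weight.} Where $|Y_i|\le\rho$, we distinguish the cases $G_i>\mu+|Y_i|$ and $G_i\le\mu+|Y_i|$ and get
$$G_i^{3/2}\le\phi''(Y_i)\,G_i^2+(\mu+|Y_i|)^{3/2}.$$
Where $|Y_i|>\rho$, Young's inequality gives
$$G_i^{3/2}\le\rho^{-1/2}|Y_i|^{1/2}G_i^{3/2}\le\rho^{-1/2}(G_i^2+Y_i^2).$$
By the first claim of Lemma \ref{lem-source}, $\int(G^2+|Y|^2)\,\d\m\lesssim D$. We integrate the two inequalities, apply \eqref{weighted} and let $\mu\to0$. Since $\max(\sqrt D,1/T)\le\Lambda\le\rho$, the result is
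$$\|G\|_{L^{3/2}(\m)}^{3/2}\lesssim\tilde a_n^{3/2}+\frac D{\rho^{1/2}}+\frac{D^{3/4}}{\rho T}\lesssim\tilde a_n^{3/2}+D^{3/4}(\Lambda/\rho)^{1/2}.$$
The second claim of Lemma \ref{lem-source} gives $b_n\lesssim\|G\|_{L^{3/2}(\m)}+\tilde a_n$, which completes the proof.
\end{proof}

\subsection{Summation over scales}

\begin{proof}[Proof of Proposition \ref{prop-key}]
Let $\eta=\Lambda/\rho_*$. If $\eta\ge1$, the claim follows from Poincar\'e's inequality, so assume $\eta<1$. Let $n_0\ge0$ be the least integer with $\rho_{n_0}\ge\sqrt{\Lambda\rho_*}$. As $\rho_0=\gamma\le\Lambda<\rho_*$, we have $\rho_{n_0}\le4\sqrt{\Lambda\rho_*}$. Consequently
\begin{equation}\label{n0}
\Lambda/\rho_n\le\eta^{1/2}\quad(n\ge n_0),\qquad2^{n_0}/K_*=(\rho_{n_0}/\rho_*)^{1/(2-2\alpha)}\lesssim\eta^{1/4}.
\end{equation}

Since $3/2\le2$, Minkowski's inequality and (ii) imply, for any random field $f$,
$$\sum_j\|P_jf\|_{L^{3/2}(\m)}^2\le\Big\|\Big(\sum_j|P_jf|^2\Big)^{1/2}\Big\|_{L^{3/2}(\m)}^2\lesssim\|f\|_{L^{3/2}(\m)}^2 .$$
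With $f=\nabla u$ this gives $\sum_ja_j^2\lesssim D$. With $f=\nabla P_{\le n}u$ it gives $\sum_{j<n}a_j^2\lesssim b_n^2$, because $P_jP_{\le n}=P_j$ for $j<n$. We use the first bound when $2^n>K_*$. When $2^n\le K_*$, we combine the second one with Lemma \ref{lem-one-scale}, \eqref{n0} and Cauchy's inequality. So there is $C_1=C_1(\alpha)$ such that, for all $n\ge n_0$,
\begin{equation}\label{recursion}
\sum_{j\le n}a_j^2\le C_1\sum_{j\ge0}2^{-|j-n|}a_j^2+C_1D\big(\eta^{1/3}+{\bf 1}_{\{2^n>K_*\}}\big).
\end{equation}

Choose $\beta\in(0,1/2]$ so small that $(1-2^{-\beta})^{-1}\ge6C_1+1$, and set
$$w_j=2^{-\beta(j-n_0)_+},\qquad V=\sum_{j\ge0}w_ja_j^2<\infty.$$
Multiply \eqref{recursion} by $w_n$ and sum over $n\ge n_0$. The left-hand side becomes $(1-2^{-\beta})^{-1}V$. Since $w_n\le2^{|j-n|/2}w_j$ and $\sum_{i\in\Z}2^{-|i|/2}<6$, the first term on the right contributes at most $6C_1V$. Absorbing it and using \eqref{n0}, we obtain
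$$V\lesssim D\big(\eta^{1/3}+(2^{n_0}/K_*)^\beta\big)\lesssim D\,\eta^{\beta/4}.$$
As $w_j\ge2^{-j/2}$, Bernstein's and Cauchy's inequalities give
$$\|u\|_{L^{3/2}(\m)}\lesssim\sum_j2^{-j}a_j\lesssim V^{1/2}\lesssim\sqrt D\,\eta^{\beta/8}.$$
Finally, interpolation and the embedding $H^1\subset L^6$ show that $\|u\|\lesssim\|u\|_{3/2}^{2/3}\|\nabla u\|^{1/3}$. The time density of $\m$ is at least $1/T$ on $[0,T/2]$. Hence H\"older's inequality yields
$$\frac2T\int_0^{T/2}\E\|u\|\,\d t\lesssim\|u\|_{L^{3/2}(\m)}^{2/3}\,D^{1/6}\lesssim\sqrt D\,\eta^{\beta/12}.$$
The proposition follows with $\delta_0=\beta/12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Euler}]
Suppose the expectation is finite, and apply Proposition \ref{prop-key} to $u(s+\cdot)$ with $T=t-s$. Since $\nu=0$, we may let $K_*\to\infty$. Then almost surely $u=0$ at a.e.\ time in $[s,s+T/2]$. By weak continuity $u(s)=0$ almost surely, a contradiction.
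\end{proof}

\section{Dissipation enhancement}\label{sec-decay}

In this section $\eps=0$ and $\|u(0)\|\le L$. We take $\delta=\delta_0$ and note that $\mathcal R=\gamma K_\nu^{2-2\alpha}/(L+\gamma)$. We first show that a fixed fraction of the energy is lost in the time $T=\nu^{-1}\mathcal R^{-\delta}$.

\begin{lemma}\label{lem-contraction}
There is $\mathcal R_0=\mathcal R_0(\alpha)\ge1$ such that, if $\mathcal R\ge\mathcal R_0$, then
$$\E\|u(t)\|^2\le\tfrac14\,\E\|u(s)\|^2\qquad\text{for all }s\in\mathcal T,\ t\ge s+T.$$
\end{lemma}

\begin{proof}
Let $r=2^{-i}L$ with $i\ge0$, and suppose that $\Gamma=\{r/2<\|u(s)\|\le r\}$ has positive probability. Since $\Gamma\in\F_s$, the process $u(s+\cdot)$ is a weak solution under $\P(\cdot\,|\,\Gamma)$. Denote the corresponding expectation by $\E_\Gamma$, and let $\tau=\nu T=\mathcal R^{-\delta}\le1$.

By \eqref{energy}, the quantity $D$ of Proposition \ref{prop-key} satisfies $D\le r^2/\tau$. The condition $\mathcal R\ge1$ forces $K_\nu\ge1$, that is, $\nu\le\gamma$. Hence $\sqrt D+\gamma+1/T\le2(L+\gamma)/\tau$. Proposition \ref{prop-key} with $K_*=K_\nu$ gives
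$$\frac2T\int_s^{s+T/2}\E_\Gamma\|u(s')\|\,\d s'\lesssim r\,\tau^{-1/2}(\tau\mathcal R)^{-\delta}=r\,\mathcal R^{\delta^2-\delta/2}\le r\,\mathcal R^{-\delta/4}.$$
For $\mathcal R_0$ large, the left-hand side is therefore at most $r/16$.

By \eqref{energy} again, $\|u(t)\|\le r$ on $\Gamma$, and $\|u(t)\|\le\|u(s')\|$ a.s.\ for a.e.\ $s'\le t$. Thus
$$\E_\Gamma\|u(t)\|^2\le r\,\E_\Gamma\|u(t)\|\le\frac{r^2}{16}\le\frac14\,\E_\Gamma\|u(s)\|^2 .$$
Now sum over $i$, using that $\|u(s)\|\le L$ and that $u(t)=0$ on $\{u(s)=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-decay}]
If $\mathcal R<\mathcal R_0$, Lemma \ref{lem-energy} gives the claim for any $c\le2\mathcal R_0^{-\delta}$.

Otherwise, put $s_0=0$ and choose inductively $s_{i+1}\in\mathcal T\cap[s_i+T,s_i+2T]$. By Lemma \ref{lem-contraction}, $\E\|u(s_i)\|^2\le4^{-i}\,\E\|u(0)\|^2$. For $t\in[s_i,s_{i+1}]$ we have $\|u(t)\|\le\|u(s_i)\|$ and $t\le2(i+1)T$. Therefore
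$$\E\sup_{t\ge0}2^{t/(2T)}\|u(t)\|^2\le\sum_{i\ge0}2^{i+1}4^{-i}\,\E\|u(0)\|^2=4\,\E\|u(0)\|^2 .$$
Since $1/T=\nu\mathcal R^\delta$, the theorem holds with $c=\min(\frac12\log2,\ 2\mathcal R_0^{-\delta})$.
\end{proof}

\section{Weak anomalous dissipation}\label{sec-WAD}

\begin{proof}[Proof of Theorem \ref{thm-WAD}]
Taking expectations in \eqref{energy} with $s=0$ gives
$$\frac1T\,\E\int_0^T\|\nabla u\|^2\,\d t\le\frac\eps\nu+\frac{\E\|u(0)\|^2}{2\nu T}.$$
Observe that $\eta_\nu=(\sqrt{\eps/\nu}+\gamma)/(\gamma K_\nu^{2-2\alpha})$. Apply Proposition \ref{prop-key} with $K_*=K_\nu$ and let $T\to\infty$. This yields
\begin{equation}\label{first-moment}
\limsup_{T\to\infty}\frac1T\int_0^T\E\|u(t)\|\,\d t\lesssim\sqrt{\eps/\nu}\;\eta_\nu^{\delta_0}.
\end{equation}

To pass to the second moment, we use the process $U$ of Lemma \ref{lem-energy}:
$$\|u(t)\|^2\le e^{-2\nu t}\|u(0)\|^2+\min\big(\|u(t)\|^2,U_t\big)\le e^{-2\nu t}\|u(0)\|^2+\|u(t)\|^{2/3}\,U_t^{2/3}.$$
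By H\"older's inequality in $(\omega,t)$, \eqref{first-moment} and the bound on $U$,
$$\limsup_{T\to\infty}\frac1T\int_0^T\E\|u(t)\|^2\,\d t\lesssim\Big(\sqrt{\eps/\nu}\;\eta_\nu^{\delta_0}\Big)^{2/3}\Big(\frac{\eps^2}{\nu^2}\Big)^{1/3}=\frac\eps\nu\,\eta_\nu^{2\delta_0/3}.$$
This is the assertion with $\delta=2\delta_0/3$. For $\alpha<2/3$, both powers of $\nu$ in $\eta_\nu$ are positive, which gives the last statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-flux}]
The law of $\|u(t)\|$ does not depend on $t$. Letting $t\to\infty$ in Lemma \ref{lem-energy}, we see that $\E\|u\|^4<\infty$. So all terms in It\^o's formula for $\frac12\|\mathsf P_Nu\|^2$ are integrable, and the stochastic integrals have mean zero. By stationarity,
$$\eps_N-\mathsf F_N=\nu\,\E\|\nabla\mathsf P_Nu\|^2 .$$
The right-hand side lies between $0$ and $\nu N^2\,\E\|u\|^2$, and Theorem \ref{thm-WAD} bounds the latter by $C\eps N^2\eta_\nu^\delta$. Since $\eps_N\to\eps$ as $N\to\infty$, the last claim follows.
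\end{proof}

\begin{thebibliography}{99}

\bibitem{Agr24} A. Agresti, On anomalous dissipation induced by transport noise. arXiv:2405.03525.

\bibitem{Agr26} A. Agresti, On the absence of blow-up in the 3D Navier--Stokes equations with transport noise. arXiv:2607.15140.

\bibitem{BGM24} M. Bagnara, F. Grotto, M. Maurelli, Anomalous regularization in Kazantsev--Kraichnan model. arXiv:2411.09482.

\bibitem{BCD11} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.

\bibitem{BCPW19} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith, F. Weber, A sufficient condition for the Kolmogorov 4/5 law for stationary martingale solutions to the 3D Navier--Stokes equations. \emph{Comm. Math. Phys.} \textbf{367} (2019), 1045--1075.

\bibitem{CM26} M. Coghi, M. Maurelli, Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity. \emph{Nonlinearity} \textbf{39} (2026).

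\bibitem{DL89} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} \textbf{98} (1989), 511--547.

\bibitem{DGP25} T. D. Drivas, L. Galeati, U. Pappalettera, Anomalous dissipation and regularization in isotropic Gaussian turbulence. arXiv:2509.10211.

\bibitem{FGL24} F. Flandoli, L. Galeati, D. Luo, Quantitative convergence rates for scaling limit of SPDEs with transport noise. \emph{J. Differential Equations} \textbf{394} (2024).

\bibitem{FG95} F. Flandoli, D. Gatarek, Martingale and stationary solutions for stochastic Navier--Stokes equations. \emph{Probab. Theory Related Fields} \textbf{102} (1995), 367--391.

\bibitem{FL21} F. Flandoli, D. Luo, High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations. \emph{Probab. Theory Related Fields} \textbf{180} (2021), 309--363.

\bibitem{Gal20} L. Galeati, On the convergence of stochastic transport equations to a deterministic parabolic one. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} \textbf{8} (2020), 833--868.

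\bibitem{GGM24} L. Galeati, F. Grotto, M. Maurelli, Anomalous regularization in Kraichnan's passive scalar model. arXiv:2407.16668.

\bibitem{GLP26} L. Galeati, E. Luongo, U. Pappalettera, Anomalous properties of 2D active scalars perturbed by rough transport noise. arXiv:2609.25897.

\bibitem{Gra14} L. Grafakos, \emph{Classical Fourier Analysis}, 3rd edition. Springer, 2014.

\bibitem{HPZZ23} M. Hofmanov\'a, U. Pappalettera, R. Zhu, X. Zhu, Anomalous and total dissipation due to advection by solutions of randomly forced Navier--Stokes equations. arXiv:2305.08090.

\bibitem{Kra68} R. H. Kraichnan, Small-scale structure of a scalar field convected by turbulence. \emph{Phys. Fluids} \textbf{11} (1968), 945--953.

\bibitem{Luo21} D. Luo, Enhanced dissipation for stochastic Navier--Stokes equations with transport noise. arXiv:2111.12931.

\bibitem{LT26} D. Luo, B. Tang, Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus. arXiv:2611.12003.

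\bibitem{LW22} D. Luo, D. Wang, Well posedness and limit theorems for a class of stochastic dyadic models. arXiv:2207.09631.

\bibitem{MR05} R. Mikulevicius, B. L. Rozovskii, Global $L_2$-solutions of stochastic Navier--Stokes equations. \emph{Ann. Probab.} \textbf{33} (2005), 137--176.

\bibitem{PS18} S. Punshon-Smith, S. Smith, On the Boltzmann equation with stochastic kinetic transport: global existence of renormalized martingale solutions. \emph{Arch. Ration. Mech. Anal.} \textbf{229} (2018), 627--708.

\bibitem{Row24} K. Rowan, On anomalous diffusion in the Kraichnan model and correlated-in-time variants. \emph{Arch. Ration. Mech. Anal.} \textbf{248} (2024).

\end{thebibliography}

\end{document}
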